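\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lip}{\operatorname{Lip}}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\begin{document}

\title{Decomposing bi-Lipschitz homeomorphisms of the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Background}

A homeomorphism $f$ between metric spaces is \emph{$L$-bi-Lipschitz} if $f$ and $f^{-1}$ are both $L$-Lipschitz. The least such $L\geq1$ is its \emph{isometric distortion}, written $\LL(f)$. Give $S^n=\R^n\cup\{\infty\}$ the spherical metric
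\[
\chi(x,y)=\frac{|x-y|}{\sqrt{1+|x|^2}\sqrt{1+|y|^2}},\qquad \chi(x,\infty)=\frac1{\sqrt{1+|x|^2}},
\]
and let $LIP(S^n)$ be its group of orientation preserving bi-Lipschitz homeomorphisms. The following problem is long-standing; see \cite[Conjecture 1.1]{FM} and \cite[p.~184]{AIM}.

\begin{conjecture}\label{conj}
For every $\epsilon>0$, each $f\in LIP(S^n)$ is a composition of finitely many $(1+\epsilon)$-bi-Lipschitz homeomorphisms.
\end{conjecture}

The case $n=1$ is elementary. When $n=2$, the measurable Riemann mapping theorem splits $f$ into quasiconformal maps of small dilatation, but these need not be bi-Lipschitz.

For $n\ge2$, the conjecture has been verified for special classes of maps. Freedman and He \cite{FH} treated the logarithmic spiral, and Gutlyanskii and Martio \cite{GM} treated related maps. Fletcher and Markovic \cite{FM} proved it for $C^1$ diffeomorphisms of $S^n$. They introduced \emph{bi-Lipschitz paths}, which are paths $h_t$ such that $\LL(h_s\circ h_t^{-1})\to1$ and $h_s\circ h_t^{-1}\to\id$ uniformly as $|s-t|\to0$, and they reached each diffeomorphism by a composition of three such paths. Their number of factors depends on the modulus of continuity of the derivative. Fletcher and Vellis \cite{FV} decomposed certain multitwists about planar Cantor sets of Assouad dimension less than one.

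For general maps, the closest result is that of David, Romney and Schul \cite{DRS}. They obtain a factorisation valid outside a set of small measure, with a number of factors that depends on how small the set is required to be. They record the removal of this set as an open problem. In the negative direction, McMillan \cite{McM} has found indecomposable quasiconformal maps of certain closed manifolds of dimension at least five.

\subsection{Main results}

We prove Conjecture \ref{conj} for $n=2$. Every map can be reached by a single bi-Lipschitz path, whose speed is controlled by the isometric distortion alone.

\begin{theorem}\label{mainthm}
For each $L\ge1$ there is a constant $C=C(L)$ with the following property. If $f\in LIP(S^2)$ is $L$-bi-Lipschitz, then there is a path $h_t\in LIP(S^2)$, $t\in[0,1]$, with $h_0=\id$ and $h_1=f$, such that for all $s,t\in[0,1]$ and $x\in S^2$,
\[
\LL(h_s\circ h_t^{-1})\le e^{C|s-t|},\qquad \chi(h_s\circ h_t^{-1}(x),x)\le C|s-t|.
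\]
\end{theorem}

Subdividing the path gives the factorisation.

\begin{theorem}\label{maincor}
Let $f\in LIP(S^2)$ be $L$-bi-Lipschitz and let $0<\epsilon\le1$. Then $f=f_N\circ\dots\circ f_1$ with $N\le C(L)/\epsilon$, where each $f_k$ is $(1+\epsilon)$-bi-Lipschitz and satisfies $\chi(f_k(x),x)<\epsilon$ for all $x$. Likewise, every $L$-bi-Lipschitz homeomorphism of the Euclidean plane is a composition of at most $C(L)/\epsilon$ homeomorphisms that are $(1+\epsilon)$-bi-Lipschitz.
\end{theorem}

\begin{remark}
If $\LL(f)=L$, then at least $(\log L)/\epsilon$ factors are needed, so the order $1/\epsilon$ is sharp. In dimension two, these theorems remove the differentiability hypothesis from \cite{FM} and the exceptional set from the theorem of \cite{DRS} on the sphere. We make no claim for $n\ge3$, since the proofs of Lemmas \ref{smooth} and \ref{block} use planar tools.
\end{remark}

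The proof cuts $f$ into layers by a stopping time, as does the corona decomposition in \cite{DRS}. Our stopping rule tests $f$ only along one line through each point. This suffices to unwind a single layer. It also ensures that the points which survive many layers meet every bi-Lipschitz curve in small length. On such a set, the width functions of Alberti, Cs\"ornyei and Preiss \cite{ACP} allow us to prescribe a derivative, and we use them to stop distortion from accumulating from layer to layer. The idea of unwinding well separated layers simultaneously appears in \cite{FV}.

Section 2 states four lemmas and deduces the theorems from them. The lemmas are proved in \S3.

\section{Outline of proof}

\subsection{Some notation}

We identify $\R^2$ with $\C$ and use the Euclidean metric unless $\chi$ is mentioned. Discs $B(x,r)$ are open, $\lambda B$ is the concentric dilate of $B$, and composition is often written as juxtaposition. A homeomorphism of $\C$ is \emph{normalised} if it preserves orientation, fixes $0$ and sends $1$ to a positive number. Fix a normalised $L$-bi-Lipschitz map $f$ of $\C$.

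The symbols $\lesssim$ and $\asymp$, and the word ``bounded'', refer to constants depending only on $L$. In an estimate for derivatives of order $j$, the constant may also depend on $j$. If $u^t(x)$ depends on a parameter $t$ in a compact interval, put
\[
\|u\|(x)=\sup_t|u^t(x)|+\sup_{s\ne t}\frac{|u^s(x)-u^t(x)|}{|s-t|}.
\]
This norm is submultiplicative. The interval is $[0,1]$ unless another is specified.

A \emph{scale} is a $1$-Lipschitz function $r:\C\to[0,\infty)$. The next definition will also be used for functions comparable to scales.

\begin{definition}
Let $r,R$ be scales. A path $g^t$ of orientation preserving homeomorphisms of $\C$ is \emph{$r$-regular} if $\LL(g^t)\lesssim1$, $\Lip(g^s-g^t)\lesssim|s-t|$, each $g^t$ is smooth on $\{r>0\}$, and there
\[
\|D^jg\|\lesssim r^{1-j}\qquad(j\ge1).
\]
It has \emph{size $R$} if $|g^s-g^t|\lesssim\min(|s-t|,1)R$. A map is $r$-regular if the constant path at that map is.
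\end{definition}

If $\LL(g)\lesssim1$ and $|g-\id|\lesssim r$, then also $|g^{-1}-\id|\lesssim r$, and so
\begin{equation}\label{compare}
r\circ g\asymp r.
\end{equation}
From this and the chain rule we get the following rules, which we use freely. If $g$ is $r$-regular, then $g^{-1}$ is $(r\circ g^{-1})$-regular, and $u^tg$ is $r$-regular for every $(r\circ g^{-1})$-regular path $u^t$. If $u^t$ is $r$-regular of size $R\gtrsim r$ and $g$ is $(R\circ(u^0)^{-1})$-regular, then $gu^t$ is $r$-regular of size $R$.

For each scale $r$ we fix a Whitney partition of unity $(\varphi_i)$ on $\{r>0\}$. Thus $\varphi_i\geq0$ is supported in a disc $B_i=B(x_i,r(x_i)/100)$, the quantities $r^j|D^j\varphi_i|$ have absolute bounds, and the indices fall into an absolute number $n_0$ of classes, in each of which the discs $50B_i$ are disjoint. Put $S_ru=\sum_i u(x_i)\varphi_i$ on $\{r>0\}$, and $S_ru=u$ elsewhere. If $|u(x_i)-u(y)|\le e(y)$ whenever $y\in B_i$, then on $\{r>0\}$
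\begin{equation}\label{whitney}
|S_ru-u|\le e,\qquad |D^jS_ru|\le C_j\,e\,r^{-j}\quad(j\ge1),
\end{equation}
with absolute constants $C_j$. The same holds with $\|\cdot\|$ in place of $|\cdot|$.

\subsection{Smoothing at a variable scale}

\begin{lemma}\label{smooth}
There are a constant $C_0=C_0(L)\geq1$ and a smooth map $F:\C\times(0,\infty)\to\C$ such that each $F(\cdot,s)$ is an orientation preserving $C_0$-bi-Lipschitz homeomorphism, and
\[
|F(x,s)-f(x)|\le C_0s,\qquad|\partial_sF|\le C_0,\qquad|D^j_{x,s}F|\lesssim s^{1-j}\quad(j\ge1).
\]
\end{lemma}

Two small constants $\kappa,\delta>0$, depending only on $L$, will be fixed in \S\ref{secblock}. For a scale $r$, put $\tilde r=\kappa S_rr$. Then $0.98\kappa r\le\tilde r\le1.02\kappa r$.

We also need a smooth maximum. For $a,b\ge0$, let $a\vee b$ be the expectation of $\max(\alpha a,\beta b)$, where $\alpha,\beta$ are independent and have a fixed smooth density of mean $1$ supported in $[0.9,1.1]$. This function is monotone, homogeneous of degree one, and smooth away from $(0,0)$. It lies between $\max(a,b)$ and $1.1\max(a,b)$, and it equals the larger argument if the other is at most half as large.

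Fix $\sigma\in(0,1)$; no constant will depend on it. Put
\[
f_\sigma=F(\cdot,\sigma),\qquad T[r](x)=F(x,\sigma\vee\tilde r(x)),\qquad r^*=C_0^{-1}\,r\circ f_\sigma^{-1}.
\]
Then $r^*$ is a scale and $|T[r]-f_\sigma|\lesssim r$.

\subsection{Layers}

Let $r$ be a scale and $v\in\C$ a unit vector, and put $\Lambda=L/\delta$. A pair $(x,s)$ with $0<s\le r(x)$ is \emph{good} if there is $\xi\in\C$ such that
\begin{equation}\label{good}
|f(x+tv)-f(x)-t\xi|\le\delta\max(|t|,s)\qquad\text{for all real }t\text{ with }|t|\le\Lambda r(x).
\end{equation}
The \emph{successor} of $r$ in the direction $v$ is the scale
\begin{equation}\label{succ}
r'(y)=\tfrac14\min\Big\{r(y),\ \inf_{(x,s)\text{ good}}(s+|x-y|)\Big\}.
\end{equation}

\begin{lemma}\label{block}
If $r'$ is a successor of $r$, then there is an $r'$-regular path of size $r$ from $T[r]$ to $T[r']$.
\end{lemma}

Let $v_0,v_1,\dots$ run periodically through a fixed finite $\delta/(2L)$-dense subset of the unit circle. Let $r_0$ be a constant scale with $r_0\geq2/\kappa$, and let $r_{j+1}$ be the successor of $r_j$ in the direction $v_j$.

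\begin{definition}\label{defthin}
A pair of scales $(b,a)$ is \emph{$\eta$-thin} if $a\le\eta b$ and there is a map $W:\R^2\to\R^2$ such that:
\begin{enumerate}
\item $|W|\le\eta b$;
\item for all $x,y$ there is a diagonal matrix $\Psi$ with entries in $[0,1]$ such that
\[
|W(x)-W(y)-\Psi(x-y)|\le\eta|x-y|;
\]
\item on $\{a>0\}$, the map $W$ is smooth and $|D^j(W-\id)|\le C_j\eta a^{1-j}$ for $j\ge1$, with $C_j$ as in \eqref{whitney}.
\end{enumerate}
\end{definition}

\begin{lemma}\label{thin}
For each $\eta>0$ there is $m=m(L,\eta)$ such that $(r_j,r_{j+m})$ and $(r_j^*,r_{j+m}^*)$ are $\eta$-thin for all $j$.
\end{lemma}

\subsection{Running many paths at once}

A \emph{metric} is a field $M$ of positive definite symmetric matrices. Its pull-back by $g$ is $g^*M=Dg^T(M\circ g)Dg$. For a metric depending on $t$, put
\[
[M]_r=\sup_{\{r>0\}}\Big(\|M\|+r\|DM\|+\sup_t|M^{-1}|+r^2\sup_t|D^2M|\Big).
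\]

\begin{lemma}\label{glue}
Let $b_0\ge a_1\ge b_1\ge\dots\ge a_n\ge b_n$ be scales. For $0\le k\le n$, let $u_k^t$, $t\in[0,t_*]$, be a $b_k$-regular path. For $k\ge1$, assume that it has size $a_k$ and that $u_k^0=\id$. For $0\le k<n$, let $\Gamma_k^t$ be metrics on $\{b_k>0\}$ with $[\Gamma_k]_{b_k}\lesssim1$.

There is $\eta>0$ such that, if every $(b_k,a_{k+1})$ is $\eta$-thin, then there are homeomorphisms $c_k^t$, $0\le k<n$, with the following properties.
\begin{enumerate}
\item The maps $\Phi^t=u_0^tc_0^tu_1^t\cdots c_{n-1}^tu_n^t$ satisfy $\log\LL(\Phi^s(\Phi^t)^{-1})\lesssim|s-t|$.
\item Each $c_k^t$ is joined to the identity by an $a_{k+1}$-regular path of size $b_k$. The metric $N_k^t=(u_0^tc_0^t\cdots u_k^tc_k^t)^*I$ satisfies $[N_k]_{a_{k+1}}\lesssim1$.
\item If, for some $t$, we have $\Gamma_k^t=(u_0^t\cdots u_k^t)^*I$ for all $k$, then $c_k^t=\id$ for all $k$.
\end{enumerate}
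The number $\eta$ and the constants in the conclusions depend only on the constants in the hypotheses. In particular, they do not depend on $n$ or $t_*$.
\end{lemma}

\subsection{Proofs of the main results}

\begin{proposition}\label{plane}
There is a path $h_t$, $t\in[0,1]$, of normalised maps from $\id$ to $f$ such that
\[
\log\LL(h_sh_t^{-1})\lesssim|s-t|,\qquad \sup_x\chi(h_sh_t^{-1}(x),x)\lesssim|s-t|.
\]
\end{proposition}

\begin{proof}
Let $m$ be an integer to be chosen, and put $R_k=r_{km}$ and $T_k=T[R_k]$. Concatenating $m$ paths from Lemma \ref{block} gives an $R_{k+1}$-regular path $G_k^t$, $t\in[0,m]$, of size $R_k$, from $T_k$ to $T_{k+1}$. Since $r_{j+1}\le r_j/4$, its constants are independent of $m$. By \eqref{compare}, $R_k\circ T_l^{-1}\asymp R_k^*$ for $l\ge k$. Choose $n\geq2$ so large that $T_{2n+1}=f_\sigma$.

We first remove the even layers. Apply Lemma \ref{glue} with
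\[
u_k^t=G_{2k}^{m-t}T_{2k+1}^{-1},\qquad a_k=R_{2k}^*,\qquad b_k=R_{2k+1}^*,\qquad\Gamma_k^t=I.
\]
By (iii), $\Phi^0=\id$. So $\Phi^tf_\sigma$ is a path from $f_\sigma$ to
\[
\Phi^mf_\sigma=T_0g_0g_1\cdots g_{n-1},\qquad\text{where }g_k=T_{2k+1}^{-1}c_k^mT_{2k+2}.
\]

Next we remove the odd layers. Follow $T_{2k+1}^{-1}G_{2k+1}^t$ from $\id$ to $T_{2k+1}^{-1}T_{2k+2}$, and then insert between these two factors the path from $\id$ to $c_k^m$ given by (ii). This yields an $R_{2k+2}$-regular path $g_k^t$, $t\in[0,m+1]$, of size $R_{2k+1}$, from $\id$ to $g_k$. By (ii), the metric
\[
(T_0g_0\cdots g_k)^*I=T_{2k+2}^*N_k^m
\]
has bounded $[\,\cdot\,]_{R_{2k+2}}$. So does $T_0^*I$. Let $\Gamma_k^t$ now interpolate linearly from $T_0^*I$ to $T_{2k+2}^*N_k^m$. Apply Lemma \ref{glue} to the paths $T_0g_0^t,g_1^t,\dots,g_{n-1}^t$, with $a_k=R_{2k+1}$ and $b_k=R_{2k+2}$. By (iii), the new corrections are trivial at both ends. We therefore get a path from $T_0$ to $\Phi^mf_\sigma$.

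In both applications, the constants in the hypotheses depend only on $L$. Hence so do the two values of $\eta$, and Lemma \ref{thin} provides an $m=m(L)$ that serves for both. After concatenating and rescaling time, we have a path $h_t$, $t\in[0,1]$, from $T_0=F(\cdot,\kappa r_0)$ to $f_\sigma$ with $\log\LL(h_sh_t^{-1})\lesssim|s-t|$. Normalise each $h_t$ by composing on the left with a rigid motion. This preserves the estimate.

Put $g=h_sh_t^{-1}$ and $\epsilon=|s-t|$, and suppose $\epsilon$ is small. John's theorem \cite{John} says that a $(1+\epsilon)$-bi-Lipschitz map of the plane is within $O(\epsilon R)$ of an isometry on each disc of radius $R$. Thus $g$ is within $O(\epsilon2^k)$ of a rotation on $B(0,2^k)$, for each integer $k$. Consecutive rotations differ by $O(\epsilon)$, and $g$ sends the positive number $h_t(1)\asymp1$ to a positive number. Hence
\begin{equation}\label{john}
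|g(x)-x|\lesssim\epsilon|x|\,(1+|\log|x||),\qquad\text{and so}\qquad\chi(g(x),x)\lesssim\epsilon.
\end{equation}
The last bound is trivial when $\epsilon$ is not small.

Now let $\sigma\to0$ and $r_0\to\infty$. By \eqref{john} and the Arzel\`a--Ascoli theorem, a subsequence of the paths converges to a path which obeys the same estimates and ends at $f$. Since $|D^2T_0|\lesssim1/r_0$, it starts at a normalised linear map of bounded distortion. The matrix of this map is upper triangular with positive diagonal, so the straight segment from the identity to it completes the path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We have $|x-y|=\chi(x,y)/(\chi(x,\infty)\chi(y,\infty))$. So a map that is $L$-bi-Lipschitz for $\chi$ and fixes $\infty$ is $L^3$-bi-Lipschitz on $\C$, and it sends $0$ to a point of modulus at most $L$. The given map can therefore be written $OJf_0$, where $O$ is a rotation of the sphere, $J$ is a rigid motion of $\C$ with $|J(0)|\le L$, and $f_0$ is normalised and $L^3$-bi-Lipschitz on $\C$.

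By the formula for $\chi$, a $K$-bi-Lipschitz map of $\C$ fixing $0$ is $K^3$-bi-Lipschitz for $\chi$. Hence the path from $\id$ to $f_0$ in Proposition \ref{plane} has the required properties. Continue it by $J_tf_0$ and then by $O_tJf_0$, where $J_t$ and $O_t$ are paths of bounded speed from the identity to $J$ and $O$, through rigid motions and rotations respectively. Finally, rescale time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maincor}]
Take $f_k=h_{k/N}h_{(k-1)/N}^{-1}$, where $N$ is the least integer greater than $C/\log(1+\epsilon)$. For the plane, use Proposition \ref{plane} in the same way, and absorb the normalising isometry into the last factor.
\end{proof}

\section{Proofs of the Lemmas}

We use standard facts about planar quasiconformal maps, for which see \cite{AIM}. These are the measurable Riemann mapping theorem, compactness of normalised families, and interior regularity for the Beltrami equation.

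\subsection{Proof of Lemma \ref{smooth}}

Following Ahlfors \cite{Ahl}, we extend nearly conformal factors to the upper half-space and compose the extensions. For a quasiconformal map $\phi$ of $\C$, let $\phi_s$ be its convolution with a fixed smooth radial mollifier rescaled to radius $s$. Put
\[
\widehat\phi(x,s)=\big(\phi_s(x),\tfrac s2|\partial\phi_s(x)|\big),
\]
where $\partial$ is the complex derivative. Let complex affine maps act on the half-space by $A(x,s)=(Ax,|A'|s)$. Then $\widehat{A\phi B}=A\widehat\phi B$.

If $\phi$ fixes $0$ and $1$ and its dilatation tends to $1$, then $\phi\to\id$ locally uniformly. Hence $\widehat\phi$ tends smoothly to $(x,s)\mapsto(x,s/2)$ near $(0,1)$. So there is an absolute $K_0>1$ such that, if $\phi$ is $K_0$-quasiconformal, the following holds at $(0,1)$. The second component of $\widehat\phi$ is positive, and $D\widehat\phi$ maps each plane of slope at most $1$ over $\C$ onto another such plane, preserving the orientation induced from $\C$. By equivariance, this holds at every point and for every $K_0$-quasiconformal $\phi$.

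By the measurable Riemann mapping theorem, $f=\phi^{(n)}\cdots\phi^{(1)}$ with $K_0$-quasiconformal factors and $n=n(L)$. Let $F$ be the first component of $\widehat{\phi^{(n)}}\cdots\widehat{\phi^{(1)}}$. Following a horizontal plane through the composition shows that $\det D_xF>0$.

Given $(x,s)$, insert affine maps at both ends and between the factors, so that $(x,s)$ becomes $(0,1)$ and all factors fix $0$ and $1$. Such $n$-tuples form a compact set, on which $F$ and its derivatives at $(0,1)$ vary continuously. Writing $d=|f(x+s)-f(x)|\asymp s$, we conclude that
\[
|F(x,s)-f(x)|\lesssim d,\qquad|D^j_{x,s}F|\lesssim ds^{-j},\qquad\det D_xF\gtrsim(d/s)^2.
\]
Thus $D_xF$ and its inverse are bounded. So $F(\cdot,s)$ is a covering map of the plane, and hence a diffeomorphism of bounded distortion. \qed

\subsection{Proof of Lemma \ref{block}}\label{secblock}

We start with two compactness statements. The first explains why one line suffices in \eqref{good}.

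\begin{lemma}\label{sector}
There is $\epsilon_0=\epsilon_0(L)\in(0,1/L)$ with the following property. Suppose that $|v|=1$, $1/(2L)\le|\xi|\le2L$, $d>0$, and
\[
|f(p+tv)-f(p)-t\xi|\le\epsilon_0d\qquad\text{for }|t|\le d/\epsilon_0.
\]
Then, whenever $|y-p|=d$ and $\tau\in[0,1]$,
\[
\big|(1-\tau)(y-p)+\tau(v/\xi)(f(y)-f(p))\big|\ge\epsilon_0d.
\]
\end{lemma}

\begin{proof}
Suppose not. Rescale so that $p=f(p)=0$ and $d=1$, and take a limit of the maps $(v/\xi)f$ along counterexamples with $\epsilon_0\to0$. We obtain an orientation preserving homeomorphism $g$ fixing a line through $0$ pointwise, and $y\ne0$ with $(1-\tau)y+\tau g(y)=0$ for some $\tau\in[0,1]$. This is impossible, since $g$ preserves each open half-plane bounded by the line.
\end{proof}

We fix $\delta=10^{-4}\epsilon_0^2$ and $K_1=12LC_0/\epsilon_0$.

Let $d$ be a positive scale. Call a map \emph{$d$-simple} if it is a composition of boundedly many maps $\id+X$, where $X$ is smooth, $\Lip X\le1/2$, and $|D^jX|\lesssim d^{1-j}$ for $j\ge0$. We say that it is supported in a set if all the fields $X$ vanish off that set. Switching on the factors $\id+tX$ one at a time, starting from the right, joins the identity to such a map by a $d$-regular path of size $d$.

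\begin{lemma}\label{disc}
A $1$-regular map that is the identity off a disc $B$ of radius $\asymp1$ is $1$-simple, with support in $2B$.
\end{lemma}

\begin{proof}
By Smale's theorem \cite{Smale}, the group of compactly supported diffeomorphisms of an open disc is path connected. Subdividing a path writes each map in question as a finite composition of smooth maps $\id+X$ supported in $2B$ with $\Lip X\le1/2$. Any map in question that is $C^1$ close to this one needs only one further factor. For given constants these maps form a $C^\infty$ compact set, so finitely many such neighbourhoods cover it. This gives uniform bounds.
\end{proof}

Let $\omega:\{r>0\}\to[0,1]$ be smooth, with absolute bounds on $r^j|D^j\omega|$. Put
\[
\rho_\omega=\sigma\vee\big(\tilde r'\vee(1-\omega)\tilde r\big),\qquad F_\omega(x)=F(x,\rho_\omega(x)),
\]
where $\tilde r'=\kappa S_{r'}r'$, and $\rho_\omega=\sigma$ on $\{r=0\}$. Then $F_0=T[r]$ and $F_1=T[r']$. Also $\rho_\omega\gtrsim r'$, and $\rho_\omega$ decreases as $\omega$ increases.

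Each of $\tilde r'$ and $(1-\omega)\tilde r$ affects $\rho_\omega$ only where it is comparable to $\rho_\omega$. So $\rho_\omega$ is smooth, $|D^j\rho_\omega|\lesssim\rho_\omega^{1-j}$, and $\Lip\rho_\omega$ is at most an absolute multiple of $\kappa$. Moreover $|\rho_\omega-\rho_{\omega'}|\le2\kappa r$. By Lemma \ref{smooth}, we can fix $\kappa=\kappa(L)<10^{-2}$ so small that
\begin{equation}\label{kappa}
\LL(F_\omega)\le2C_0,\qquad K_1\Lip\rho_\omega\le\tfrac1{100},\qquad|F_\omega^{-1}F_{\omega'}-\id|\le\tfrac r{20}
\end{equation}
for all such $\omega,\omega'$. The map $F_\omega$ is $\rho_\omega$-regular.

The main work is the following local statement, in which $B_i$ is a Whitney disc for $r$.

\begin{lemma}\label{local}
If $\omega$ is supported in $5B_i$, then there is a $\rho_\omega$-regular path of size $r$ from $F_0$ to $F_\omega$ which is independent of $t$ off $20B_i$.
\end{lemma}

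\begin{proof}
Translate and rescale so that $x_i=0$ and $r(0)=10$. Then $5B_i=B(0,\frac12)$, $20B_i=B(0,2)$, and $7\le r\le13$ on $B(0,3)$. Write $\rho=\rho_\omega$ and $u=F_0^{-1}F_\omega$, so that $u$ is the identity off $B(0,\frac12)$. If $\sigma\ge1$ in these units, then $u=\id$. So we may assume $\rho\lesssim1$ on $B(0,3)$. Since $F_0$ has bounded derivatives there, it is enough to join $\id$ to $u$ by a $\rho$-regular path of size $1$ supported in $B(0,2)$.

Let $\epsilon_1=\epsilon_1(L)>0$ be small. If $\rho\ge\epsilon_1$ on $B(0,3)$, then Lemma \ref{disc} gives the path. Assume from now on that this is not the case.

\medskip\noindent\emph{Step 1: a finite set of marked points.}
Call a good pair $(x,s)$ \emph{admissible} if $|x|\le0.6$ and $s+K_1\rho(x)\le10^{-3}$. We claim that for each $y\in B(0,3)$ there is an admissible pair with
\begin{equation}\label{near}
e:=s+K_1\rho(x)+|x-y|\asymp\rho(y).
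\end{equation}
The bound $e\ge\rho(y)$ always holds. If $\rho(y)<\epsilon_1$, then $|y|\le\frac12$ and $r'(y)\le\rho(y)/(0.98\kappa)<r(y)/4$. So \eqref{succ} gives a good pair with $s+|x-y|\le5\rho(y)/\kappa$. It satisfies \eqref{near}, and it is admissible because $\epsilon_1$ is small. In particular, admissible pairs exist. If $\rho(y)\ge\epsilon_1$, any of them satisfies \eqref{near}.

A \emph{candidate} is a disc $B(p,\ell)$ with
\[
p=x+t_0v,\qquad\ell=s+K_1\rho(x)+|t_0|/100,
\]
where $(x,s)$ is admissible and $|t_0|\le1/10$. Then $|p|\le0.7$ and $\ell\le0.002$, and \eqref{kappa} gives $\ell\ge K_1\rho(p)\geq\sigma$. Select candidates successively so that their doubles are disjoint, each time taking one whose radius is at most twice the infimum of the radii still available. The process ends with finitely many discs $B(p,\ell_p)$, $p\in P$. The centre of any candidate of radius $\ell$ is within $6\ell$ of $P$.

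Given $y\in B(0,3)$, take the pair in \eqref{near} and put $t_0=\min(1/10,100e)\asymp\rho(y)$. The candidates centred at $x$ and $x+t_0v$ have radii at most $t_0/50$. Hence
\begin{equation}\label{two}
\text{there are }p,q\in P\text{ with}\quad|p-y|+|q-y|\lesssim\rho(y)\lesssim|p-q|.
\end{equation}
For a finite set $Q$, let $d_Q(y)$ be the distance from $y$ to the second nearest point of $Q$. This is a positive scale. If $p,q$ are the two points of $P$ nearest to $y$, then $2d_P(y)\ge|p-q|\ge\rho(p)\ge\rho(y)-d_P(y)$. With \eqref{two} and the inequalities $\rho(p)\le\ell_p\le d_P(p)$, this gives
\begin{equation}\label{dP}
d_P\asymp\rho\ \text{ on }B(0,3),\qquad d_P\asymp\ell_p\ \text{ on }B(p,2\ell_p),\qquad d_P\gtrsim1\ \text{ off }B(0,1).
\end{equation}

\medskip\noindent\emph{Step 2: moving the marked points.}
Fix the vector $\xi$ in \eqref{good} for one admissible pair. Taking $t=\Lambda$ shows that $1/(2L)\le|\xi|\le2L$, and that the vector of any other admissible pair is within $2\delta+4L/\Lambda=6\delta$ of $\xi$. So all admissible pairs satisfy \eqref{good} with this one $\xi$, and with $7\delta$ in place of $\delta$.

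Let $p=x+t_0v\in P$ and $\ell_p\le d\le3$. For $|t|\le d/\epsilon_0$ we get
\[
|f(p+tv)-f(p)-t\xi|\le7\delta(|t|+2|t_0|+2s)\le7\delta(\epsilon_0^{-1}+200)d\le\epsilon_0d.
\]
Thus Lemma \ref{sector} applies. If $|y-p|=d$, replacing $f$ by $F_\omega$ in its conclusion costs at most $2LC_0(\rho(p)+\rho(y))\le6LC_0d/K_1=\epsilon_0d/2$. So the maps
\[
H^\tau=(1-\tau)\id+\tau(v/\xi)(F_\omega-F_\omega(0)),\qquad\tau\in[0,1],
\]
satisfy
\begin{equation}\label{avoid}
|H^\tau(y)-H^\tau(p)|\ge\tfrac12\epsilon_0|y-p|\qquad(p\in P,\ \ell_p\le|y-p|\le3).
\end{equation}
In particular, the restrictions $H^\tau|_P$ have bounded distortion and bounded image.

We extend this motion of $P$ to the plane. For an integer $n$, let $Q_j=H^{j/n}(P)$, let $\pi_j:\C\to Q_j$ be a nearest point map, and put $e_j=H^{(j+1)/n}(H^{j/n}|_P)^{-1}-\id$ on $Q_j$. Both the supremum and the Lipschitz constant of $e_j$ are $\lesssim1/n$. Let $X_j$ be $S_{d_{Q_j}}(e_j\circ\pi_j)$ multiplied by a fixed bump function equal to $1$ on all the $Q_j$. If a Whitney disc for $d_{Q_j}$ contains $q\in Q_j$, then $\pi_j$ sends its centre to $q$. So $X_j=e_j$ on $Q_j$. By \eqref{whitney}, $|D^lX_j|\lesssim n^{-1}d_{Q_j}^{1-l}$ for $l\ge1$. Fix $n=n(L)$ so that $\Lip X_j\le1/2$, and define
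\[
g^0=\id,\qquad g^\tau=\big(\id+(n\tau-j)X_j\big)g^{j/n}\quad\text{for }j\le n\tau\le j+1.
\]
Then $g^\tau=H^\tau$ on $P$, and so $d_{Q_j}\circ g^{j/n}\asymp d_P$. Hence $g^\tau$ is a $d_P$-regular path of size $1$ with bounded support.

Put
\[
h=(g^1)^{-1}H^1,\qquad U=\overline{B(0,2)}\setminus\bigcup_{p\in P}B(p,\ell_p).
\]
The homeomorphism $h$ has bounded distortion, fixes $P$ pointwise, and satisfies $|D^jh|\lesssim\rho^{1-j}$ on $B(0,3)$ for $j\geq1$. By \eqref{avoid}, $(g^\tau)^{-1}H^\tau|_U$ is a homotopy in $\C\setminus P$ from the inclusion to $h|_U$. Since $U$ is a deformation retract of $\C\setminus P$, the map $h$ is homotopic to the identity of $\C\setminus P$.

\medskip\noindent\emph{Step 3: on $U$, the map $h$ agrees with a $d_P$-simple map $\tilde h$ of bounded support.}
We use the isotopy of Earle and McMullen \cite{EM}. It is built from the barycentric extension of Douady and Earle \cite{DE}, which has the following properties. Each orientation preserving homeomorphism of $\partial\D$ extends to a homeomorphism of $\overline\D$ that is a diffeomorphism of $\D$. The extension commutes with composition on either side by conformal automorphisms, and the identity extends to the identity. It is continuous from the uniform topology to the $C^\infty$ topology on compact subsets of $\D$. If the boundary map has a $K$-quasiconformal extension, then its barycentric extension is $K^*(K)$-quasiconformal.

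Let $\mu$ be the Beltrami coefficient of $h$. Let $\phi^t$ be the quasiconformal map of $\C$ with coefficient $t\mu$ that fixes two chosen points of $P$. Then $\phi^0=\id$ and $\phi^1=h$. Lift $\phi^t:\C\setminus P\to\C\setminus\phi^t(P)$ to the universal covers, take the barycentric extension of the boundary values, and descend. After filling in the punctures, we obtain uniformly quasiconformal maps $E^t$ of $\C$ with $E^t=\phi^t$ on $P$.

Clearly $E^0=\id$. By Step 2, some lift of $h$ commutes with the covering group. The limit set of this group is all of $\partial\D$, so the lift is the identity there, and $E^1=\id$. Thus
\[
h^t=(E^t)^{-1}\phi^t
\]
runs from $\id$ to $h$ and fixes $P$ pointwise.

The dilatations of $\phi^s(\phi^t)^{-1}$ and $E^s(E^t)^{-1}$ tend to $1$ as $|s-t|\to0$, at a rate depending only on $L$. For $\phi^t$ this is clear. For $E^t$, choose a covering $\pi:\D\to\C\setminus P$ that sends $0$ to any given point, and normalise the lifts of $\phi^t$ to fix $0$ and $1$. These lifts have coefficients $t\pi^*\mu$. So they lie in a fixed compact family and are uniformly equicontinuous in $t$. The Beltrami coefficient at $0$ of the barycentric extension is a uniformly continuous function on that family, and the assertion follows.

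Now fix $y\in U$, and temporarily translate and rescale so that $y=0$ and $\rho(y)=1$. For each $p\in P$ we have $|p|\ge\ell_p\ge\rho(p)\ge1-|p|$, so $B(0,\frac12)$ misses $P$. Compose $\phi^t$ and $E^t$ on the left with the same affine map, so that both fix the two points in \eqref{two}. This leaves $h^t$ unchanged. Now $\phi^t$, $E^t$ and $h^t$ lie in a compact family of homeomorphisms depending only on $L$. By the previous paragraph, $h^s(h^t)^{-1}\to\id$ locally uniformly as $|s-t|\to0$, at a uniform rate.

These maps also obey derivative bounds. On a disc of radius $\asymp1$ about $0$, all derivatives of $\mu$ are bounded. Interior regularity then bounds the derivatives of $\phi^t$, and of its inverse, on a smaller disc and its image. Next let $z\in h^t(B(0,\frac14))$. By compactness, $z$ and $E^t(z)$ have bounded modulus and lie at distance $\asymp1$ from $P$ and $E^t(P)$ respectively. The hyperbolic densities of the two punctured planes at these points are $\asymp1$, by comparison with a disc and with the complement of the two points in \eqref{two}. Covering maps centred at $z$ and $E^t(z)$ therefore have bounded derivatives there, as do their local inverses. The corresponding lift of $E^t$ fixes $0$, and it is the barycentric extension of a map in a fixed compact family. So the derivatives of $E^t$ at $z$, and of its inverse at $E^t(z)$, are bounded.

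It follows that $h^s(h^t)^{-1}$ has bounded derivatives of all orders on a disc of radius $\asymp1$ about $h^t(0)$. Hence it converges to the identity in $C^1$ on a slightly smaller disc, again at a uniform rate. Also $d_P(h^t(0))\asymp1$.

Return to the previous coordinates. We have shown that there is $\epsilon_2=\epsilon_2(L)>0$ such that, given $\theta>0$ and $n\geq n(L,\theta)$, the fields $Y_j=h^{(j+1)/n}(h^{j/n})^{-1}-\id$ satisfy
\[
|Y_j|\le\theta d_P,\qquad|DY_j|\le\theta,\qquad|D^lY_j|\lesssim d_P^{1-l}
\]
on the discs $B(z,\epsilon_2d_P(z))$, $z\in h^{j/n}(U)$. Take cut-off functions $\psi_j$ supported in the union of these discs, equal to $1$ on $h^{j/n}(U)$, and with $|D^l\psi_j|\lesssim d_P^{-l}$. For small $\theta=\theta(L)$ we have $\Lip(\psi_jY_j)\le1/2$. The composition of the maps $\id+\psi_jY_j$ is the required $\tilde h$.

\medskip\noindent\emph{Step 4: the complement of $U$.}
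We have $g^1\tilde h=H^1$ on $U$. Define $\Theta$ to be $(v/\xi)(F_0-F_\omega(0))$ on $B(0,2)$ and $g^1\tilde h$ off $B(0,1)$. These two diffeomorphisms of the plane agree on the overlap, so $\Theta$ is a diffeomorphism. It has bounded support, and it is $1$-regular by \eqref{dP}. By Lemma \ref{disc}, $\Theta^{-1}$ is $1$-simple with bounded support.

The map $\Theta^{-1}g^1\tilde h$ agrees with $u$ off the discs $B(p,\ell_p)$. Therefore
\[
u=\Theta^{-1}g^1\tilde h\,\zeta,
\]
where $\zeta$ is the identity off these discs. By \eqref{dP}, $|D^j\zeta|\lesssim\ell_p^{1-j}$ on $B(p,\ell_p)$ for $j\geq1$. Apply Lemma \ref{disc} in each disc after rescaling. Since the doubled discs are disjoint, $\zeta$ is $d_P$-simple.

Switching on $\zeta$, $\tilde h$, $g^\tau$ and $\Theta^{-1}$ in this order gives a $d_P$-regular path of size $1$ from $\id$ to $u$, supported in a disc of bounded radius. Conjugate the path by a fixed $1$-regular radial map which is the identity on $B(0,1)$ and sends that disc into $B(0,2)$. The endpoints are unchanged, and by \eqref{dP} the new path is $\rho$-regular.
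\end{proof}

We now prove Lemma \ref{block}. Let $\omega_l$ be the sum of the functions $\varphi_i$ in the first $l$ classes, so that $\omega_0=0$ and $\omega_{n_0}=1$. It suffices to join $F_{\omega_{l-1}}$ to $F_{\omega_l}$.

For $i$ in the $l$th class, take a standard cut-off $\psi_i$ equal to $1$ on $2B_i$ and supported in $5B_i$, and put $\rho_i=\rho_{\psi_i\omega_l}$. Two applications of Lemma \ref{local} give a $\rho_i$-regular path $G_i^t$ of size $r$ from $F_{\psi_i\omega_{l-1}}$ to $F_{\psi_i\omega_l}$, independent of $t$ off $20B_i$. Let
\[
q_i=(G_i^0)^{-1}F_{\omega_{l-1}}.
\]
This map is the identity on $2B_i$. Off $B_i$ we have $\rho_i=\rho_{\psi_i\omega_{l-1}}\ge\rho_{\omega_{l-1}}$. Hence $|q_i-\id|\lesssim\rho_i$ everywhere, and $\rho_i\circ q_i\asymp\rho_i\gtrsim r'$ by \eqref{compare}.

So $G_i^tq_i$ is an $r'$-regular path of size $r$ starting at $F_{\omega_{l-1}}$. By \eqref{kappa}, it is independent of $t$ off $30B_i$. Its endpoint equals $F_{\omega_l}$ on $B_i$. Off $B_i$ the endpoint equals $F_{\omega_{l-1}}$, because $q_i$ preserves $\C\setminus B_i$ and $G_i^1=G_i^0$ there. The discs $50B_i$ of one class are disjoint, so all these paths can be run at the same time. The result is the required path from $F_{\omega_{l-1}}$ to $F_{\omega_l}$. \qed

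\subsection{Proof of Lemma \ref{thin}}

The $3$-variation of a function $h\mapsto A_h$ is the supremum of $(\sum_i|A_{h_{i+1}}-A_{h_i}|^3)^{1/3}$ over finite monotone sequences. We use the following inequality of Bourgain; see also \cite{JSW}.

\begin{theorem}[{\cite[\S3]{Bour}}]\label{var}
For $g\in L^2(\R)$, let $Vg(t)$ be the $3$-variation of $h\mapsto h^{-1}\int_t^{t+h}g$ on $(0,\infty)$. Then $\|Vg\|_{L^2}\le C\|g\|_{L^2}$ for an absolute constant $C$.
\end{theorem}

\begin{lemma}\label{curves}
Given $\lambda\ge1$ and $\theta>0$, the following holds for all $m\geq m(L,\lambda,\theta)$ and all $j$. If $\gamma:\R\to\C$ is a $\lambda$-bi-Lipschitz embedding, and $I$ is an interval with centre $t_0$ and radius $\ell\ge r_j(\gamma(t_0))/\lambda$, then
\[
|\{t\in I:r_{j+m}(\gamma(t))>0\}|\le\theta|I|.
\]
\end{lemma}

\begin{proof}
Put $G=(\gamma,f\circ\gamma)$, $\Delta_h(t)=(G(t+h)-G(t))/h$ and $\delta'=\delta/(4\lambda L)$. Let $p=p(L,\lambda)$ be a large integer, and let $m\geq(J+1)p$. Suppose that $t\in I$ and that $x=\gamma(t)$ has $r_{j+m}(x)>0$. Put $h_i=r_{j+ip}(x)$ for $1\le i\le J+1$. Since $r_j(x)\le2\lambda\ell$, we have $h_1\le\ell$.

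We claim that, for each $i\le J$, the set $\{\Delta_h(t):h_{i+1}\le|h|\le h_i\}$ has diameter greater than $\delta'$. Suppose not. Write $\Delta_{h_i}(t)=(e,|e|\xi)$, so that $1/\lambda\le|e|\le\lambda$ and $|\xi|\le L$. Since $p$ is large, there is $k$ in the middle third of $[j+ip,j+(i+1)p]$ with $|v_k-e/|e||\le\delta/(2L)$. For $\tau=h|e|$ and $h_{i+1}\le|h|\le h_i$, comparing $x+\tau v_k$ with $\gamma(t+h)$ gives
\[
|f(x+\tau v_k)-f(x)-\tau\xi|\le\tfrac12\delta|\tau|+(L+1)\delta'|h|\le\delta|\tau|.
\]
For smaller $|\tau|$, the left side is at most $2L\lambda h_{i+1}$. The scales drop by a factor of at least $4$ at each step, so for large $p$ we have $\Lambda r_k(x)\le h_i/\lambda$ and $2L\lambda h_{i+1}\le\delta r_{k+1}(x)$. Thus $(x,r_{k+1}(x))$ is good for $r_k$ and $v_k$. Then \eqref{succ} gives $r_{k+1}(x)\le r_{k+1}(x)/4$, a contradiction.

Let $V^\pm(t)$ be the $3$-variation of $h\mapsto\Delta_{\pm h}(t)$ on $(0,\ell]$, and let
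\[
Z(t)=V^+(t)+V^-(t)+\Big(\sum_{2^k\le\ell}|\Delta_{2^k}(t)-\Delta_{-2^k}(t)|^2\Big)^{1/2}.
\]
By the claim, for each $i$ one of three things happens. Either $\Delta_h(t)$ or $\Delta_{-h}(t)$ oscillates by more than $\delta'/3$ on $[h_{i+1},h_i]$, or $|\Delta_h(t)-\Delta_{-h}(t)|>\delta'/3$ for a power of two $h\in(h_{i+1},h_i]$. Hence $Z(t)\ge(J/3)^{1/3}\delta'/3$.

On the other hand, $\Delta_h(t)$ is an average of $G'1_{2I}$ when $t\in I$ and $|h|\le\ell$. Theorem \ref{var} controls $V^\pm$ in $L^2(I)$. Plancherel's theorem controls the third term, because the Fourier multiplier taking $G'$ to $\Delta_h-\Delta_{-h}$ is $O(\min(|h\nu|,|h\nu|^{-1}))$ at frequency $\nu$. So $\int_IZ^2\lesssim\lambda^2|I|$. Chebyshev's inequality finishes the proof when $J$ is large.
\end{proof}

Let $(b,a)$ be either pair in Lemma \ref{thin}, and let $0<\theta<1$. By a \emph{graph} we mean a curve $\gamma(t)=t+iy(t)$ with $y$ real and $\Lip y\le1/\theta$. For a graph, the function $\ell(t)=\theta b(\gamma(t))/4$ is $\frac12$-Lipschitz. Apply Lemma \ref{curves} to $\gamma$ or to $f_\sigma^{-1}\gamma$, with $\lambda=4C_0/\theta$. For large $m=m(L,\theta)$, the set $\{a\circ\gamma>0\}$ then occupies at most a fraction $\theta/4$ of each interval $(t-\ell(t),t+\ell(t))$.

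Any compact subset of $[t_1,t_2]\cap\{a\circ\gamma>0\}$ is covered by finitely many of these intervals, with centres in $[t_1,t_2]$ and overlap at most two. They lie in $[t_1-\ell(t_1),t_2+\ell(t_2)]$, which has length at most $2(t_2-t_1)+2\ell(t_2)$. Therefore
\begin{equation}\label{width}
\int_{t_1}^{t_2}\big(1_{\{a>0\}}(\gamma(t))-\theta\big)\,dt\le\theta\,b(\gamma(t_2)).
\end{equation}

We now use a variant of the width function of Alberti, Cs\"ornyei and Preiss; see \cite{ACP,AM}. Put
\[
w_1(x)=\sup\Big\{\int_{t_1}^{t_2}\big(1_{\{a>0\}}(\gamma(t))-\theta\big)\,dt-s\Big\},
\]
where the supremum is over all graphs $\gamma$, all $t_1\le t_2$ and all $s\ge0$ with $\gamma(t_2)=x+s$. By \eqref{width}, $0\le w_1\le\theta b$. For $h>0$ and real $k$ with $|k|\le h/\theta$, we have
\begin{gather*}
w_1(x+h)\le w_1(x)+h,\qquad w_1(x+h+ik)\ge w_1(x)-\theta h,\\
w_1(x+h)\ge w_1(x)+(1-\theta)h\quad\text{if }[x,x+h]\subset\{a>0\}.
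\end{gather*}
For the first inequality, increase $s$ by $h$. For the second, append a segment with increment $h+ik$ to the graph. For the third, decrease $s$ by $h$ if $s\ge h$, and otherwise append the segment $[x+s,x+h]$. The first two inequalities show that $w_1$ is $2\theta$-Lipschitz on vertical lines, and that its horizontal difference quotients lie in $[-\theta,1]$.

Define $w_2$ in the same way with the coordinates exchanged, and put $W_0=(w_1,w_2)$. In the rest of this proof, $C$ denotes absolute constants. The map $W_0$ satisfies (i) and (ii) of Definition \ref{defthin} with $C\theta$ in place of $\eta$, and $W_0-\id$ is locally $C\theta$-Lipschitz on $\{a>0\}$. Let
\[
W=\id+S_a(W_0-\id).
\]
By \eqref{whitney}, $W$ satisfies (iii) with $C\theta$ in place of $\eta$. Also $|W-W_0|\le C\theta a$, and $W-W_0$ is locally $C\theta$-Lipschitz on $\{a>0\}$, hence globally so. Thus $W$ still satisfies (i) and (ii) with $C\theta$ in place of $\eta$. Take $\theta$ small enough that $C\theta\le\eta$, and $m$ large enough that also $4^{-m}\le\eta$. \qed

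\subsection{Proof of Lemma \ref{glue}}

Let $B-1$ be the given bound for the $[\Gamma_k]_{b_k}$. We construct the $c_k$ by induction so that $[N_k]_{a_{k+1}}\le B$. We suppress $t$ from the notation. Put $N_{-1}=I$, and let
\[
M_k=(u_0c_0\cdots c_{k-1}u_k)^*I=u_k^*N_{k-1}\qquad\text{on }\{b_k>0\}.
\]
For $k\ge1$, the track $t\mapsto u_k^t(x)$ has speed $\lesssim a_k(x)$, and $a_k\asymp a_k(x)$ along it by \eqref{compare}. So the inductive hypothesis gives, on $\{a_k>0\}$,
\begin{equation}\label{transport}
\|N_{k-1}\circ u_k\|+a_k\|(DN_{k-1})\circ u_k\|+a_k^2|(D^2N_{k-1})\circ u_k|\lesssim B.
\end{equation}
Since $u_k$ is $b_k$-regular and $b_k\le a_k$, the chain rule gives $[M_k]_{b_k}\le B'$. The same holds for $k=0$. Here $B'$ depends only on the constants in the hypotheses, and not on $k$ or $\eta$. The same is true of the constants in $O(\cdot)$ below.

Write $M,\Gamma,b,a$ for $M_k,\Gamma_k,b_k,a_{k+1}$. Let $W$ be the map of Definition \ref{defthin}, and put $\lambda=\sqrt\eta$. On $\{b>0\}$, the positive definite matrix
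\[
A_0=M^{-1/2}\big(M^{1/2}\Gamma M^{1/2}\big)^{1/2}M^{-1/2}
\]
solves $A_0MA_0=\Gamma$. It is a smooth function of $(M,\Gamma)$, so $\|A_0\|+|A_0^{-1}|+b\|DA_0\|=O(1)$. Put $A_0=I$ on $\{b=0\}$, and let $A=S_{\lambda b}A_0$. Then $A$ is positive definite and $\|A\|+|A^{-1}|=O(1)$. By \eqref{whitney},
\begin{equation}\label{A}
\|A-A_0\|=O(\lambda),\qquad\|D^jA\|=O((\lambda b)^{-j}).
\end{equation}
Define
\[
c(x)=c_k(x)=x+(A(x)-I)W(x).
\]
Then $\|c-\id\|=O(\eta b)$.

We check that $c$ has bounded distortion. For all $x,y$,
\[
|A(x)-A(y)|\,|W(y)|=O(\lambda|x-y|).
\]
This follows from \eqref{A} if $|x-y|\le b(y)/2$, and from $|W(y)|\le2\eta|x-y|$ otherwise. Hence, with $\Psi$ as in Definition \ref{defthin},
\[
c(x)-c(y)=\big(I+(A(x)-I)\Psi\big)(x-y)+O(\lambda|x-y|).
\]
The determinant of $I+(A-I)\Psi$ is affine in each diagonal entry of $\Psi$. Its values at the corners of $[0,1]^2$ are $1$, $A_{11}$, $A_{22}$ and $\det A$, which are all positive and bounded below. So this matrix has bounded inverse. For small $\eta$, the map $c$ is therefore an embedding of the plane with bounded distortion, and hence a homeomorphism.

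The same expansion gives $\Lip(c^s-c^t)=O(|s-t|)$. The argument also applies with $I+\tau(A-I)$ in place of $A$, so the maps $\id+\tau(A-I)W$, $\tau\in[0,1]$, have bounded distortion too.

On $\{a>0\}$ we have $Dc-A=(A-I)(DW-I)+(DA)W$. Using \eqref{A}, Definition \ref{defthin} and $a\le\lambda^2b$, we find that there
\begin{equation}\label{c}
\|Dc-A_0\|=O(\lambda),\qquad\|D^jc\|=O(\lambda a^{1-j})\quad(j\ge2).
\end{equation}
In particular, for each $t$, the path $\tau\mapsto\id+\tau(A-I)W$ is $a$-regular of size $b$.

From $[M]_b\le B'$ and $\|c-\id\|=O(\eta b)$ we get
\begin{equation}\label{M}
\|M\circ c-M\|=O(\eta),\qquad b\|(DM)\circ c\|+b^2|(D^2M)\circ c|=O(1).
\end{equation}
For the dependence on $t$ in the first estimate, write the increment of $M\circ c-M$ as
\[
\big[(M^s-M^t)\circ c^s-(M^s-M^t)\big]+\big[M^t\circ c^s-M^t\circ c^t\big].
\]
Each bracket is $O(\eta|s-t|)$, by the bound on $\|DM\|$.

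Now $N_k=Dc^T(M\circ c)Dc$ and $\Gamma=A_0MA_0$. So \eqref{c}, \eqref{M} and $a\le\eta b$ give
\[
\|N_k-\Gamma\|+a\|DN_k\|+a^2|D^2N_k|=O(\lambda)\qquad\text{on }\{a>0\}.
\]
For $\eta$ small, independently of $k$, this implies $[N_k]_a\le B$. The induction is complete, and (ii) is proved.

Under the hypothesis of (iii), suppose that $c_0^t,\dots,c_{k-1}^t$ are the identity. Then $M_k^t=\Gamma_k^t$, so $A_0^t=A^t=I$ and $c_k^t=\id$. This proves (iii).

It remains to prove (i). Each $c_k$ is the identity on $\{b_k=0\}$, and each $u_k$ with $k\ge1$ is the identity on $\{a_k=0\}$. Lipschitz maps that agree on a set have the same derivative almost everywhere on it. So, almost everywhere,
\[
\Phi^*I=\begin{cases}
u_0^*I&\text{on }\{b_0=0\},\\
c_k^*M_k&\text{on }\{b_k>0=a_{k+1}\},\quad 0\le k<n,\\
u_k^*N_{k-1}&\text{on }\{a_k>0=b_k\},\quad 1\le k<n,\\
u_n^*N_{n-1}&\text{on }\{a_n>0\}.
\end{cases}
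\]
These sets partition the plane and do not depend on $t$. By \eqref{transport}, \eqref{M} and the Lipschitz bounds for $u_k^s-u_k^t$ and $c_k^s-c_k^t$, the metric $(\Phi^t)^*I$ is bounded above and below, and $|(\Phi^s)^*I-(\Phi^t)^*I|\lesssim|s-t|$ almost everywhere. Thus the singular values of the derivative of the bi-Lipschitz homeomorphism $\Phi^s(\Phi^t)^{-1}$ are $e^{O(|s-t|)}$ almost everywhere, which gives (i). \qed

\begin{thebibliography}{99}

\bibitem{Ahl} L. V. Ahlfors, \emph{Extension of quasiconformal mappings from two to three dimensions}, Proc. Nat. Acad. Sci. U.S.A. 51 (1964), 768--771.

\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, \emph{Structure of null sets in the plane and applications}, European Congress of Mathematics, Eur. Math. Soc., 2005, 3--22.

\bibitem{AM} G. Alberti and A. Marchese, \emph{On the differentiability of Lipschitz functions with respect to measures in the Euclidean space}, Geom. Funct. Anal. 26 (2016), 1--66.

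\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem{Bour} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989), 5--41.

\bibitem{DRS} G. C. David, M. Romney and R. Schul, \emph{Factorization and piecewise affine approximation of bi-Lipschitz mappings on large sets}, arXiv:2409.05825.

\bibitem{DE} A. Douady and C. J. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986), 23--48.

\bibitem{EM} C. J. Earle and C. McMullen, \emph{Quasiconformal isotopies}, Holomorphic functions and moduli I, Springer, 1988, 143--154.

\bibitem{FM} A. Fletcher and V. Markovic, \emph{Decomposing diffeomorphisms of the sphere}, Bull. Lond. Math. Soc. 44 (2012), 599--609.

\bibitem{FV} A. N. Fletcher and V. Vellis, \emph{Decomposing multitwists}, arXiv:2106.00054.

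\bibitem{FH} M. H. Freedman and Z.-X. He, \emph{Factoring the logarithmic spiral}, Invent. Math. 92 (1988), 129--138.

\bibitem{GM} V. Gutlyanskii and O. Martio, \emph{Rotation estimates and spirals}, Conform. Geom. Dyn. 5 (2001), 6--20.

\bibitem{John} F. John, \emph{Rotation and strain}, Comm. Pure Appl. Math. 14 (1961), 391--413.

\bibitem{JSW} R. L. Jones, A. Seeger and J. Wright, \emph{Strong variational and jump inequalities in harmonic analysis}, Trans. Amer. Math. Soc. 360 (2008), 6711--6742.

\bibitem{McM} B. B. McMillan, \emph{Indecomposable quasiconformal maps of manifolds}, arXiv:2605.21894.

\bibitem{Smale} S. Smale, \emph{Diffeomorphisms of the $2$-sphere}, Proc. Amer. Math. Soc. 10 (1959), 621--626.

\end{thebibliography}

\end{document}
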